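\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\bv}{\mathbf v}
\newcommand{\bV}{\mathbf V}
\newcommand{\bA}{\mathbf A}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Chaos at the optimal rate for the Landau equation]
{Propagation of chaos for the Landau equation at the optimal rate}
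\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two systems of $N$ particles approximating the 3D homogeneous Landau equation:
Kac's conservative system for all $\gamma\in[-3,1]$, Coulomb interaction included, and the system of
Fournier and Hauray for all $\gamma\in(-2,0)$. The initial velocities are independent, and their density has
finite Fisher information and finite moments of all orders. We prove that an event of probability $p$ for
$N$ independent samples of the Landau solution has probability at most $Cp^\theta+CN^{-3/2}$ for the
particle system. Hence the empirical measure converges at the optimal rate $N^{-1/2}$ in squared Wasserstein
distance. For Kac's system the estimates are uniform in time and, if the initial density also has a Gaussian
lower bound, the normalized relative entropy is $O(1/N)$ uniformly in time, which is again optimal.
\end{abstract}

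\maketitle

\section{Introduction and main results}

\subsection{The Landau equation}
In a spatially homogeneous plasma, the density $f_t(v)$ of velocities $v\in\R^3$ is governed by
\begin{equation}\label{landau}
\partial_t f_t(v)=\frac12\diver_v\int_{\R^3}a(v-w)\big[f_t(w)\nabla f_t(v)-f_t(v)\nabla f_t(w)\big]dw,
\end{equation}
where $a(z)=|z|^\gamma(|z|^2\Id-z\otimes z)$ and $\gamma\in[-3,1]$. We put $b(z)=\diver a(z)=-2|z|^\gamma z$.
The value $\gamma=-3$ corresponds to the Coulomb interaction, and the potential is called moderately soft
when $\gamma\in(-2,0)$. Mass, momentum and energy are conserved, and the entropy decreases. So does the
Fisher information, by a theorem of Guillen and Silvestre \cite{GS}.

Fournier and Hauray \cite{FH} derived \eqref{landau} from a particle system for moderately soft potentials.
They obtained a rate when $\gamma>-1$, which is optimal when $\gamma>-1/4$, and they expected the optimal rate to hold
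for every $\gamma$. We prove this for a large class of initial data, both for their system and for the
conservative system of Kac.

\subsection{Some notation}
We write $\jb v=(1+|v|^2)^{1/2}$. For a probability measure $g$ on $\R^3$ we set $m_k(g)=\int\jb v^kg(dv)$,
and $I(g)=4\int|\nabla\sqrt g|^2$ is its Fisher information. For a kernel $k$, we write
$k(g,v)=\int k(v-w)g(dw)$. The quadratic Wasserstein distance is $W_2$. For two densities on $(\R^3)^N$, the
normalized relative entropy is $H(F|G)=N^{-1}\int F\log(F/G)$.

\subsection{The limit solution}
Throughout the paper, $f_0$ is a probability density such that
\begin{equation}\label{hyp}
I(f_0)<\infty\qquad\hbox{and}\qquad m_k(f_0)<\infty\quad\hbox{for all }k.
\end{equation}
It may be unbounded, or compactly supported. We denote by $M$ the Maxwellian with the same momentum and energy,
and by $f$ the solution to \eqref{landau} built in Proposition \ref{reg}. This solution belongs to
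$L^1_{loc}([0,\infty),L^\infty)$ and has moments of all orders, so it is the one singled out by the uniqueness theorems of
\cite{DV,Fou,FGue,Vil}.

\subsection{The particle systems}
In both systems, $V_1(0),\dots,V_N(0)$ are independent with law $f_0$, and
$\mu^N_t=N^{-1}\sum_i\delta_{V_i(t)}$.

\step{Case} (K). Here $\gamma\in[-3,1]$ and $T=\infty$. Kac's system is
\begin{equation}\label{kac}
dV_i=\frac1N\sum_{j\ne i}b_\eta(V_i-V_j)\,dt+\frac1{\sqrt N}\sum_{j\ne i}a_\eta^{1/2}(V_i-V_j)\,dB_{ij},
\end{equation}
where $(B_{ij})_{i<j}$ are independent 3D Brownian motions and $B_{ji}=-B_{ij}$. It conserves momentum and
energy pathwise. We allow any $\eta\in[0,N^{-1/2}]$. For $\eta=0$ we set $(a_0,b_0)=(a,b)$; this singular system is
well-posed, see the appendix. For $\eta>0$ we set $(a_\eta,b_\eta)(z)=\vartheta^2(|z|/\eta)(a,b)(z)$, where
$\vartheta:[0,\infty)\to[0,1]$ is smooth, vanishes near $0$ and equals $1$ on $[1,\infty)$.

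\step{Case} (N). Here $\gamma\in(-2,0)$ and $T\in[1,\infty)$. The Nanbu-type system of \cite{FH} is
\begin{equation}\label{nanbu}
dV_i=b_\eta(\mu^N_t,V_i)\,dt+\big(a_\eta(\mu^N_t,V_i)\big)^{1/2}dB_i,
\end{equation}
with independent Brownian motions $B_i$ and $(a_\eta,b_\eta)=(a,b)\star\phi_\eta$, where $\phi_\eta$ is the uniform
density on $B(0,\eta)$. We allow any $\eta\in(0,N^{-1/2}]$. This system is well-posed by \cite[Proposition 1.5]{FH}.

\smallskip
We denote by $F^N_t$ the law of $\bV_t=(V_1(t),\dots,V_N(t))$ and by $F^{N,k}_t$ its $k$-marginal.

\subsection{Convergence results}
Our main result says that what is unlikely for independent particles is unlikely for the particle system.

\begin{thm}\label{main}
Assume \eqref{hyp}, in case {\rm(K)} or {\rm(N)}. There are $C>0$ and $\theta\in(0,1)$, depending only on
$\gamma$, $f_0$ and $T$, such that for all $N\ge2$, all $t\in[0,T)$ and all Borel sets $E\subset(\R^3)^N$,
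\[
F^N_t(E)\le C\big(f_t^{\otimes N}(E)\big)^\theta+CN^{-3/2}.
\]
\end{thm}

Recall that $T=\infty$ in case (K). The rates known for independent samples then carry over.

\begin{thm}\label{rates}
Under the same assumptions, there is $C$ such that for all $N\ge 2$ and $t\in[0,T)$,
\begin{itemize}
\item[(i)] $\E[W_2^2(\mu^N_t,f_t)]\le CN^{-1/2}$;
\item[(ii)] $\E[|\int\varphi\,d(\mu^N_t-f_t)|^2]\le C/N$ for every measurable $\varphi:\R^3\to[-1,1]$;
\item[(iii)] $\|F^{N,k}_t-f_t^{\otimes k}\|_{TV}\le C\sqrt{k/N}$ for $1\le k\le N$.
\end{itemize}
\end{thm}

\begin{thm}\label{entropy}
In case {\rm(K)}, assume \eqref{hyp} and that $f_0(v)\ge c_0e^{-B_0|v|^2}$ for some $c_0,B_0>0$. There is $C$ such that
for all $N\geq 2$,
\[
\sup_{t\ge0}H\big(F^N_t\,|\,f_t^{\otimes N}\big)\le\frac CN.
\]
\end{thm}

\begin{rk}
The rates in Theorem \ref{rates}-(i)-(ii) are attained at $t=0$; for (i), take $f_0$ made of two bumps at positive
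distance. The rate in Theorem \ref{entropy} is attained at any time $t$ at which $|v|^2$ has different variances
under $f_t$ and $f_0$. Indeed, the energy being conserved, $N^{-1/2}\sum_i(|v_i|^2-\int|v|^2f_0)$ has different Gaussian
limits under $F^N_t$ and $f_t^{\otimes N}$, whence $\liminf_NNH(F^N_t|f_t^{\otimes N})>0$.
\end{rk}

\subsection{Comments}
For \eqref{nanbu}, the rate of \cite[Theorem 1.6]{FH} in Theorem \ref{rates}-(i) is
$N^{-(1-6/q)(2+2\gamma)/3}+N^{-1/2}$, when $\gamma\in(-1,0)$ and $f_0$ has a moment of order $q\geq 8$. For $\gamma\in(-2,-1]$, that paper
proves convergence without rate.

For \eqref{kac}, rates were obtained by Carrapatoso \cite{Car} when $\gamma=0$ and by Fournier and Guillin
\cite{FGui2} when $\gamma\in[0,1]$. For $\gamma=0$, Feng, Liu and Wang \cite{FLW} proved the uniform in time bound
$H(F^N_t|f_t^{\otimes N})\le C_\e N^{-1/2+\e}$. In the Coulomb case, after the partial results \cite{MPS,CG}, convergence
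without rate was proved by Feng and Wang \cite{FW1} and by Tabary \cite{Tab1}. The closest result to ours is the recent
one of Feng and Wang \cite{FW2}. For $\gamma=-3$, assuming that $f_0$ is bounded by a Maxwellian and that
$|\nabla^k\log f_0|\le C\jb v^k$ for $k=1,2$, they show that
\[
H(F^N_t|f_t^{\otimes N})\le\frac CNe^{Ct\sqrt{\log N}}\qquad\hbox{and}\qquad
\sup_{t\ge0}H(F^N_t|f_t^{\otimes N})\le Ce^{-c(\log N)^{1/5}}.
\]
The assumptions of \cite{FLW,FW2} imply those of Theorem \ref{entropy}, which replaces all these bounds by $C/N$.

Our results do not contain those of \cite{FH}. There, finite entropy and finitely many moments suffice, and the
initial velocities need not be independent. We have not reached the optimal rate in that generality. We also do not claim
that Theorem \ref{rates}-(iii) is optimal for fixed $k$.

As in the relative entropy method of Jabin and Wang \cite{JW}, we measure how far $f_t^{\otimes N}$ is from solving
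the master equation. Several ingredients are shared with \cite{FW2}: this defect is written as a flux (see also
\cite{Tab2}), the dissipation is shown to be coercive on well-spread configurations, and $\nabla\log f$ is bounded by
Bernstein's method. The improvement has two sources.

First, we do not estimate the entropy, but an $L^{q(t)}$ norm of a solution to the backward Kolmogorov equation.
The moving exponent is borrowed from Gross \cite{Gr}, and the backward equation was used for this problem, in
another way, in \cite{FW1}. Since the backward solution lies between $0$ and $1$, we may discard any set of configurations whose
probability under $f_t^{\otimes N}$ is smaller than all powers of $1/N$.

Second, we bound the flux with a self-normalized inequality, in the spirit of \cite{PLS}. The growth rate in the
Gr\"onwall argument is then an $L^2$ norm of the collision flux of $f_t$, rather than a supremum. This norm is integrable near
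$t=0$ because the Fisher information is finite. In case (K), it is integrable near $t=\infty$ because the entropy
dissipation controls it.

\subsection{Plan of the paper}
Section \ref{secell} deals with ellipticity, Section \ref{secpde} with the limit equation and Section \ref{secconc}
with independent samples. The main inequality is proved in Section \ref{secmain}, and the theorems in Section
\ref{secend}. The appendix treats \eqref{kac} with $\eta=0$.

\subsection{Final notation}
The constants $C,c>0$ never depend on $N$, $\eta$ or $t$. We set
\[
z=v-w,\quad\tau=t\wedge1,\quad\omega=t+1/t,\quad p=\nabla\log f_t,\quad
\bar a=a\star f_t,\quad\bar b=b\star f_t,\quad\bar c=-\diver\bar b\ge0,
\]
so that \eqref{landau} reads $2\partial_tf=\diver(\bar a\nabla f-\bar bf)=\bar a:\nabla^2f+\bar cf$. The entropy dissipation is
\[
D=\frac14\iint a(z):(p(v)-p(w))^{\otimes2}f(v)f(w)\,dvdw.
\]
We write $X\preceq Y$ if for every $\e>0$ there is $C_\e$ such that $X\le C_\e(1+t)^\e Y$. We will often use
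the Hardy and Sobolev inequalities in the form
\begin{equation}\label{hardy}
\sup_v\int|v-w|^{-2}g(w)dw\le I(g),\qquad\|g\|_{L^3}\le CI(g).
\end{equation}

\section{Ellipticity estimates}\label{secell}

Let $R=2\sqrt{m_2(f_0)}$ and fix a smooth $\zeta$ with $\one_{B(0,R)}\le\zeta\le\one_{B(0,R+1)}$. For a polynomial $P$ on $\R^3$,
let $|P|$ be the Euclidean norm of its coefficients. We measure the spread of a probability measure $\mu$ by the concave
functional
\[
\lambda(\mu)=\inf\Big\{\int P^2\zeta\,d\mu\;:\;\deg P\le2,\ |P|=1\Big\}.
\]

\begin{lem}\label{spread}
There is $\kappa>0$ such that $\lambda(g)\ge4\kappa$ for every probability density $g$ with $I(g)\le I(f_0)+1$ and
$m_2(g)\le2m_2(f_0)$.
\end{lem}

\begin{proof}
Such densities are bounded in $L^3$ and give mass at least $1/2$ to $B(0,R)$. If the claim failed, weak compactness would
provide $g\in L^3$, nonnegative with $\int_{B(0,R)}g\ge1/2$, and $P\neq0$ such that $\int P^2\zeta g=0$. But $P\ne0$ almost everywhere.
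\end{proof}

The next lemma applies both to $f_t$ and to empirical measures. Point (i) is a variant of \cite[Proposition 4]{DV} and
\cite[Lemma 6.2]{FH}. Point (ii) adapts the entropy dissipation estimate of Desvillettes \cite{Des}; compare
\cite[Proposition 5.8]{FW2}.

\begin{lem}\label{ell}
There are $r,c>0$ such that for every probability measure $\mu$ with $\lambda(\mu)\ge\kappa$,
\begin{itemize}
\item[(i)] $a(\mu,v)\ge c\jb v^\gamma\Id$ for all $v$;
\item[(ii)] for every $\xi\in L^2(\mu,\R^3)$, there are $\alpha\in\R^3$ and $\beta\in\R$ such that
\[
c\int\jb v^{-3}|\xi(v)-\alpha-\beta v|^2\mu(dv)\le\iint_{|z|\ge r}a(z):(\xi(v)-\xi(w))^{\otimes2}\mu(dv)\mu(dw).
\]
\end{itemize}
\end{lem}

\begin{proof}
Put $\nu=\zeta\mu$. We have $a(z):e^{\otimes2}=|z|^\gamma|z\times e|^2$, and $|z|$ is comparable to $\jb v$ when $|z|\ge r$ and
$|w|\le R+1$. If $|e|=1$, then $\int|z\times e|^2\nu(dw)\ge2\kappa$ because $z\times e$ is affine in $w$. The region $|z|<r$
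contributes at most $r^2$ to this integral, and (i) follows if $r^2\le\kappa$.

For (ii), let $q(v,w)=z\times(\xi(v)-\xi(w))$ and $Q(v)=\int|q(v,w)|^2\nu(dw)$. Since $\lambda(\mu)\ge\kappa$, there are affine functions
$\theta_1,\theta_2,\theta_3$, with coefficients bounded by $C$, such that $\int\theta_kd\nu=0$ and $\int w\theta_k(w)\nu(dw)=e_k$. Then
$\int q(v,w)\theta_k(w)\nu(dw)+e_k\times\xi(v)$ is an affine function of $v$. As $\sum_ke_k\times(e_k\times\xi)=-2\xi$, there are a
vector $\alpha$ and a matrix $B$ such that
\[
\xi(v)=\alpha+Bv+\xi_0(v),\qquad|\xi_0(v)|^2\le CQ(v).
\]
Hence $z\times Bz=q-z\times(\xi_0(v)-\xi_0(w))$ satisfies $\iint|z\times Bz|^2d\nu d\nu\le C\int Qd\nu$. For fixed $w$, $z\times Bz$ is a
polynomial in $v$ with quadratic part $v\times Bv$, which vanishes identically only if $B$ is scalar. Therefore
$|B-\beta\Id|^2\le C\int Qd\nu$ with $\beta=\Tr B/3$. Thus $\tilde\xi=\xi-\alpha-\beta v$ satisfies
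\[
\int\jb v^{-3}|\tilde\xi|^2d\mu\le C\iint\jb v^{-3}|q(v,w)|^2\mu(dv)\nu(dw),
\]
with $C$ independent of $r$. Now $q$ is unchanged if $\xi$ is replaced by $\tilde\xi$. So the region $|z|<r$ contributes at most
$Cr^2$ times the left-hand side, and is absorbed if $r$ is small. On the rest, $\jb v^{-3}\le C_r|z|^\gamma$.
\end{proof}

\section{Regularity estimates for the Landau equation}\label{secpde}

\subsection{Moments and Sobolev norms}
We set $\|g\|_{s,k}=\|\jb v^kg\|_{H^s}$.

\begin{prop}\label{reg}
Under \eqref{hyp}, there is a solution $f\in C([0,\infty),L^1)$ to \eqref{landau}, smooth and positive for $t>0$, such that
$I(f_t)\le I(f_0)$ and, for all $k,s\ge0$,
\[
m_k(f_t)\preceq1,\qquad\|f_t\|_{s,k}\preceq\tau^{-s/2}.
\]
Moreover, for all $k,n\geq 0$,
\begin{equation}\label{coef}
\begin{gathered}
\bar a\ge c\jb v^\gamma\Id,\qquad|\bar a|+|\nabla\bar a|+|\bar b|\preceq\jb v^3,\qquad
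\tau^{7/8}|\bar c|+\tau^{11/8}|\nabla\bar c|\preceq\jb v^2,\\
\jb v^k|\nabla^nf_t|\preceq\tau^{-1-n/2}.
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
By \cite[Theorem 1.2]{GS}, an initial density bounded by a Maxwellian gives a global classical solution, positive and in the
Schwartz class for $t>0$, with nonincreasing Fisher information. We first work with such solutions, with constants
depending only on the initial moments and Fisher information. The entropy being bounded, $\int_0^\infty D\,dt\le C$.

\step{Step 1: moments.} We argue as in \cite{CDH}. For $k\ge4$ and $\varphi=\jb v^k$,
\[
m_k'=-\frac14\iint a(z)(p(v)-p(w))\cdot(\nabla\varphi(v)-\nabla\varphi(w))f(v)f(w)\,dvdw.
\]
Split $a$ with a radial cutoff into a part carried by $|z|\le2$ and a part carried by $|z|\ge1$. By the Cauchy--Schwarz
inequality, and since $\gamma+4\ge0$, the first contributes at most $C(Dm_km_{k-4})^{1/2}$. We integrate the second by parts. As
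$a(z)z=0$, the cutoff is not differentiated, and we get the integral of the cutoff times $\frac k2|z|^\gamma\Psi f(v)f(w)$, where
\[
\Psi=-(\jb v^{k-2}-\jb w^{k-2})(\jb v^2-\jb w^2)+\tfrac{k-2}2|v\times w|^2(\jb v^{k-4}+\jb w^{k-4}).
\]
By symmetry, let $|w|\le|v|$. If $\jb w\le\e_k\jb v$ with $\e_k$ small, then $|z|\ge2$ and $|z|^\gamma\Psi\le-c\jb v^{k+\gamma}$. In any case,
$|v\times w|\le|z||w|$ gives $|z|^\gamma\Psi\le C\jb w^2\jb v^{k+\gamma-1}$ for $|z|\ge1$, because $(\gamma+2)_+\le\gamma+3$. Altogether,
\[
m_k'\le CDm_k-cm_{k+\gamma}+Cm_{k+\gamma-1}+C\le CDm_k+C,
\]
so $m_k\le C_k(1+t)$. This holds for all $k$, so H\"older's inequality gives $m_k\preceq1$. Interpolating with the $L^3$ bound,
$\|f\|_{0,k}\preceq1$.

\step{Step 2: coefficients.} The lower bound on $\bar a$ follows from Lemmas \ref{spread} and \ref{ell}. If $K$ is $\nabla a$ or $b$,
then $|K(z)|\le C(|z|^{-2}+|z|^2)$. With \eqref{hardy}, this gives the second bound in \eqref{coef}. Since $H^{3/4}\subset L^4$ and
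$|z|^{-2}\in L^{4/3}_{loc}$, it also gives
\begin{equation}\label{conv}
|K\star g|\le C\jb v^2\|g\|_{3/4,4}.
\end{equation}

\step{Step 3: derivatives.} Fix $n\ge1$ and set $y=\|f\|_{H^n}^2$ and $\Delta=1+\|f\|_{n+1,-3/2}$. Interpolation in weighted Sobolev
spaces and Step 1 show that $\|f\|_{s,k}\preceq\Delta^{s/(n+1)}$ for all $s<n+1$ and all $k$. For $|\alpha|\le n$,
\[
\frac d{dt}\|\partial^\alpha f\|_{L^2}^2=-\int\bar a:(\nabla\partial^\alpha f)^{\otimes2}-\int\nabla\partial^\alpha f\cdot\Gamma_\alpha,
\]
where $\Gamma_\alpha$ is a sum of terms $(K\star\partial^\beta f)\partial^{\beta'}f$ with $|\beta|+|\beta'|=|\alpha|$. By \eqref{conv},
$\|\Gamma_\alpha\|_{0,3/2}\preceq\Delta^{(n+3/4)/(n+1)}$. Young's inequality gives $y'+c\Delta^2\preceq1$, while
$y^{1+1/n}\preceq\Delta^2$. Comparison with an ODE yields $y\preceq\tau^{-n}$. A last interpolation with Step 1 gives
$\|f\|_{s,k}\preceq\tau^{-s/2}$. The rest of \eqref{coef} follows from \eqref{conv} and $H^2\subset L^\infty$.

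\step{Step 4: general data.} We truncate $\sqrt{f_0}$, normalize, convolve the resulting density with a Gaussian, and pass to the
limit by Ascoli's theorem. The limit is positive by the strong maximum principle. The flux $\bar a\nabla f-\bar bf$ is
bounded in $L^1$ for $t\le1$, so the initial condition is attained weakly. It is attained in $L^1$ because $f_t$ is tight and
bounded in $W^{1,1}$.
\end{proof}

\subsection{Logarithmic derivatives}
We express everything in terms of $\ell(v)=\omega\,(1+1/f_t(v))$, whose small powers will be harmless.

\begin{prop}\label{score}
For all $\e\in(0,1/2]$, $k\ge0$, $t>0$ and $v,w\in\R^3$,
\begin{gather}
\jb v\le C_\e\ell(v)^\e,\qquad\int(1+|z|^{-2})\ell(w)^\e f(w)dw\le C\omega^{2\e},\label{s1}\\
|p|^2+\frac{|\nabla^2f|}f\le C_\e\frac{\ell^\e}\tau,\qquad|p(v)-p(w)|\le C_\e\frac{|z|}\tau\big(\ell(v)\ell(w)\big)^\e,\label{s2}\\
\int\jb v^k|p|^2f\le C_{k,\e}\,\omega^\e.\label{s3}
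\end{gather}
\end{prop}

\begin{proof}
By \eqref{coef}, $\jb v^k\le C_k\omega/f$ for all $k$. Next, $\int\sqrt f\le C\sqrt{m_4}$, so that $\int\ell^{1/2}f\le C\omega$. For $|z|\le1$
we use \eqref{hardy} and $\ell^\e f\le C\omega^\e(1+f)$. This proves \eqref{s1}.

\step{Step 1.} Fix $n\ge2$ and let $g=f^{1/n}$. We show that $|\nabla g|\le C_n\tau^{-1/2}\omega^{1/n}$. We have
\[
2\partial_tg=\bar a:\nabla^2g+(n-1)g^{-1}\bar a\nabla g\cdot\nabla g+\bar cg/n.
\]
On the cylinder $[t-\tau/2,t]\times B(v_0,1)$, \eqref{coef} gives $\bar a\ge L^{-1}\Id$ and
$|\bar a|+|\nabla\bar a|+\tau|\bar c|+\tau^{3/2}|\nabla\bar c|\le L$, with $1\le L\preceq\jb{v_0}^3$. Set $G=|\nabla g|^2$ and
$\mathcal D=2\partial_t-\bar a:\nabla^2-2(n-1)g^{-1}\bar a\nabla g\cdot\nabla$. Differentiating the equation,
\begin{align*}
\mathcal DG&\le-\frac2L\Big(|\nabla^2g|^2+\frac{G^2}{g^2}\Big)
+CL\Big(\sqrt G|\nabla^2g|+\frac{G^{3/2}}g+\frac G\tau+\frac{g\sqrt G}{\tau^{3/2}}\Big)\\
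&\le-\frac{G^2}{Lg^2}+CL^3\Big(\frac G\tau+\frac{g\sqrt G}{\tau^{3/2}}\Big).
\end{align*}
Let $\phi$ be a cutoff equal to $1$ at $(t,v_0)$ and to $0$ on the parabolic boundary, with
$\tau|\partial_t\phi|+|\nabla\phi|+|\nabla^2\phi|\le C$. At a positive maximum of $\phi^2G$, we have $\phi\nabla G=-2G\nabla\phi$ and
\[
0\le\mathcal D(\phi^2G)\le\phi^2\mathcal DG+CLG\big(\tau^{-1}+\phi\sqrt G/g\big).
\]
So $y=\phi\sqrt{\tau G}/g$ satisfies $y^2\le CL^4(1+y+1/y)$ at that point, whence $y\le CL^4$. Thus
$|\nabla g(t,v_0)|\le CL^4\tau^{-1/2}\sup g$. The supremum over the cylinder is $\preceq\tau^{-1/n}\jb{v_0}^{-12}$ by \eqref{coef}, and the
claim follows.

\step{Step 2.} Let $r(v)=c_n\tau^{1/2}(f(v)/\omega)^{1/n}$, with $c_n$ small. By Step 1, $|p|\le C/r$, and $f$ is comparable to $f(v)$ on
$B(v,r(v))$. Since $\|\nabla^nf\|_\infty\le C\omega\tau^{-n/2}$, interpolation on this ball gives
\[
r(v)^2|\nabla^2f(v)|\le C\sup_{B(v,r(v))}f+Cr(v)^n\|\nabla^nf\|_\infty\le Cf(v).
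\]
Hence $|\nabla p|\le Cr(v)^{-2}$ on $B(v,r(v))$. Separating the cases $|z|\le r(v)$ and $|z|>r(v)$, we get
$|p(v)-p(w)|\le C|z|(r(v)^{-2}+r(w)^{-2})$. As $r^{-2}\le C\ell^{2/n}/\tau$ and $n$ is arbitrary, \eqref{s2} follows.

Finally, \eqref{s1} and \eqref{s2} bound $\int\jb v^k|p|^2f$ by $C_k\omega^2$ for every $k$. Interpolating with $\int|p|^2f\le I(f_0)$
gives \eqref{s3}.
\end{proof}

\subsection{Large time behavior}
The following result is of a known type, see \cite{TV,CDH}. We give a proof valid for all $\gamma$.

\begin{prop}\label{relax}
For all $k$, we have $\sup_tm_k(f_t)<\infty$ and $\|f_t-M\|_{L^1}+\int_t^\infty D\le C_k(1+t)^{-k}$.
\end{prop}

\begin{proof}
Let $t\ge1$. By \eqref{hardy} and \eqref{s3}, $D\preceq1$. Lemma \ref{ell} provides $\xi=p-\alpha-\beta v$ with
$\int\jb v^{-3}|\xi|^2f\le CD$. Since $\lambda(f_t)\ge\kappa$ and $I(f_t)\le C$, we have $|\alpha|+|\beta|\preceq1$. Hence
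$\int\jb v^k|\xi|^2f\preceq1$ for all $k$, and $\int|\xi|^2f\preceq D^{1-\e}$ for all $\e\in(0,1/2]$ by H\"older's inequality.

The field $p-\nabla\log M$ is orthogonal in $L^2(f)$ to all fields $\alpha'+\beta'v$. The logarithmic Sobolev inequality thus
shows that $H=\int f\log(f/M)$ satisfies $H\le C\int|p-\nabla\log M|^2f\le C\int|\xi|^2f$. Consequently
\[
H'=-D\le-c_\e(1+t)^{-1/2}H^{1/(1-\e)},
\]
and $H$ decays faster than any power of $t$. We conclude with Pinsker's inequality and
$|m_k(f_t)-m_k(M)|^2\le\|f_t-M\|_{L^1}(m_{2k}(f_t)+m_{2k}(M))$.
\end{proof}

The last lemma, proved with the barriers of \cite[Section 2.1]{FW2}, is only needed for Theorem \ref{entropy}.

\begin{lem}\label{lower}
If $f_0\ge c_0e^{-B_0|v|^2}$, there are $c,B>0$ such that $f_t\ge ce^{-B|v|^2}$ for all $t\ge0$.
\end{lem}

\begin{proof}
We have $\Tr\bar a\le C\jb v^{\gamma+2}$. When $\gamma<-2$, this is seen by treating the region $|w|>|v|/2$ with the Cauchy--Schwarz
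inequality and \eqref{hardy}. For $g=e^{-B|v|^2}$ with $B\ge B_0$ large, the lower bound on $\bar a$ shows that
$\bar a:\nabla^2g=(4B^2\bar av\cdot v-2B\Tr\bar a)g$ is nonnegative for $|v|\ge1$, and at least $-2Lg$ everywhere, for some $L$. As
$\bar c\ge0$, $c_0e^{-Lt}g$ is a subsolution to the linear equation $2\partial_th=\diver(\bar a\nabla h-\bar bh)$. So
$\int(c_0e^{-Lt}g-f_t)_+$ is nonincreasing, hence zero. By Proposition \ref{relax} and \eqref{coef}, $f_t\to M$ uniformly, so that
$\inf\{f_t(v):t\ge0,\,|v|\le1\}>0$. It remains to compare $f$ with $cg$ on $\{t\ge1,\,|v|\ge1\}$.
\end{proof}

\section{Concentration for independent particles}\label{secconc}

In this section and the next one, $\E$ refers to $\bv=(v_1,\dots,v_N)$ with law $\rho_t=f_t^{\otimes N}$. An event is
\emph{overwhelming} if its complement has probability at most $C_kN^{-k}$ for every $k$, uniformly in the times considered.
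For a symmetric function $h(v,w)\ge0$, we set
\[
h_1(v)=\int h(v,w)f(w)dw,\quad\bar h=\int h_1f,\quad\Lambda_h=\frac1{N^2}\sum_{i\ne j}h(v_i,v_j)+\frac1N\sum_ih_1(v_i).
\]
For a vector-valued kernel $K$, we set $\bar K(v)=\int K(v,w)f(w)dw$ and
\[
S_K=\sum_i\Big|\frac1N\sum_{j\ne i}\big(K(v_i,v_j)-\bar K(v_i)\big)\Big|^2.
\]

\begin{lem}\label{self}
Let $X=S_K$ with $|K|^2\le h$, or $X=N^{-1}|\sum_{j\in\cN}\xi(v_j)|^2$ with $\cN\subset\{1,\dots,N\}$, $\int\xi f=0$ and
$|\xi|^2\le h_1$. Then $\E[X]\le\bar h$ and, for all $A>\bar h$,
\[
\E\big[e^{X/(16A)}\one_{\{\Lambda_h\le A\}}\big]\le4.
\]
\end{lem}

\begin{proof}
The first claim is a variance computation. For the second one, consider i.i.d. square integrable random vectors $\xi_j$, and put
$Z=\sum_j(\xi_j-\E\xi_j)$ and $\Sigma=\sum_j(|\xi_j|^2+\E|\xi_j|^2)$. We claim that
\begin{equation}\label{sn}
\E\big[\Sigma\,e^{|Z|^2/(8\Sigma)}\big]\le\sqrt2\,\E[\Sigma].
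\end{equation}
The function $(x,y)\mapsto ye^{|x|^2/(8y)}$ is convex, since $ye^{s/y}$ is convex in $(s,y)$ and increasing in $s$. By Jensen's
inequality, we may replace $Z$ and $\Sigma$ by $\sum_j(\xi_j-\xi_j')$ and $\sum_j(|\xi_j|^2+|\xi_j'|^2)$, where $(\xi'_j)$ is an independent
copy. By symmetry, we may then multiply the $x_j=\xi_j-\xi_j'$ by independent random signs $\e_j$. The classical bound
$\E\exp(|\sum\e_jx_j|^2/(4\sum|x_j|^2))\le\sqrt2$, for fixed $x_j$, gives \eqref{sn}.

For $X=S_K$, we apply \eqref{sn}, conditionally on $v_i$, to $(K(v_i,v_j))_{j\ne i}$. Denote by $Z_i,\Sigma_i$ the corresponding variables
and put $w_i=\Sigma_i/(2N^2A)$. Then $X/(16A)=\sum_iw_i|Z_i|^2/(8\Sigma_i)$, and $\sum_iw_i\le1$ when $\Lambda_h\le A$. By convexity,
\[
\E\big[e^{X/(16A)}\one_{\{\Lambda_h\le A\}}\big]\le1+\sum_i\E\big[w_ie^{|Z_i|^2/(8\Sigma_i)}\big]\le1+\sqrt2\,\bar h/A.
\]
The other case is the same, with the single weight $\Sigma/(2NA)$.
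\end{proof}

\begin{lem}\label{size}
Let $\delta\in(0,1/8]$ and $t\in[N^{-2},N]$. Assume that for all $\e>0$,
\begin{equation}\label{envelope}
h(v,w)\le C_\e\tau^{-1}\big(\ell(v)\ell(w)\big)^\e\big(1+|z|^{-2}\wedge N^{2-2\delta}\big).
\end{equation}
Then the event $\{\Lambda_h\le10\bar h+N^{-\delta}/\tau\}$ is overwhelming.
\end{lem}

\begin{proof}
If $\xi_i\in[0,B]$ is an adapted sequence, then $\exp(\sum_i(\xi_i-2\E_{i-1}\xi_i)/B)$ is a supermartingale. So, with $x=\log^2N$,
\begin{equation}\label{chernoff}
\sum_i\xi_i\le2\sum_i\E_{i-1}\xi_i+xB\quad\hbox{with probability at least }1-e^{-x}.
\end{equation}
Fix $k$. By \eqref{s1}, $\max_i\ell(v_i)\le N^k$ outside an event of probability $CN^{3-k/2}$. We may thus replace $h$ by
$\tilde h=h\one_{\{\ell(v)\vee\ell(w)\le N^k\}}$ and $h_1$ by $g=h_1\one_{\{\ell\le N^k\}}\geq\tilde h_1$. By \eqref{envelope} and \eqref{s1} with $\e$
small,
\[
g\le B_1:=C_kN^{\delta/2}/\tau,\qquad\tilde h\le B_2:=C_kN^{2-3\delta/2}/\tau.
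\]
We use \eqref{chernoff} three times. First, $\sum_ig(v_i)\le2N\bar h+xB_1$. Second, conditionally on $v_i$,
$\xi_i:=\sum_{j<i}\tilde h(v_i,v_j)\le B:=2NB_1+xB_2$. Third, $\sum_i\xi_i\wedge B\le2N\sum_jg(v_j)+xB$. Outside a further event of
probability $(N+2)e^{-x}$, we obtain $\Lambda_h\le10\bar h+9xB_1/N+2x^2B_2/N^2$. This is at most $10\bar h+N^{-\delta}/\tau$ for $N$ large,
and $k$ is arbitrary.
\end{proof}

We say that $X\ge0$ is \emph{controlled by} $A$ if $\E[e^{X/A}\one_\Omega]\le4$ for some overwhelming event $\Omega$. By convexity, if $X$
and $X'$ are controlled by $A$ and $A'$, then $X+X'$ is controlled by $A+A'$. Under \eqref{envelope}, both $\Lambda_h$ and the variables of
Lemma \ref{self} are controlled by $C(\bar h+N^{-\delta}/\tau)$. Finally, assume that $X$ is controlled by $A$ and that
$\|X\|_{L^{5/4}}\le CN^C$. The entropy inequality applied to $X\one_\Omega$, and H\"older's inequality on $\Omega^c$, give for $0<\psi\le1$
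\begin{equation}\label{dv}
\int\psi^2X\rho_t\le A\int\psi^2\log\Big(\frac{5\psi^2}{\int\psi^2\rho_t}\Big)\rho_t+C_kN^{-k}.
\end{equation}

\section{The main inequality}\label{secmain}

We assume here that $\eta>0$. In both cases the generator $\cL$ of the system has adjoint
$\cL^*\rho=\frac12\diver(\bA\nabla\rho-\mathbf b\rho)$. With $\mu^N=N^{-1}\sum_i\delta_{v_i}$ and $z_{ij}=v_i-v_j$,
\begin{align*}
(\bA\xi)_i&=\frac1N\sum_ja_\eta(z_{ij})(\xi_i-\xi_j),&\mathbf b&=0&&\hbox{in case (K)},\\
(\bA\xi)_i&=a_\eta(\mu^N,v_i)\xi_i,&\mathbf b_i&=b_\eta(\mu^N,v_i)&&\hbox{in case (N)}.
\end{align*}
We introduce
\[
\cE_t(\psi)=\int\nabla\psi\cdot\bA\nabla\psi\,\rho_t,\qquad\cB_t(\psi)=\int\psi^2(\cL^*\rho_t-\partial_t\rho_t).
\]
We set $t_N=N^{-7/4}$. In case (K), we take $\delta=1/8$ and $T_N=N^{\delta/4}$. In case (N), we take $\delta=(1/8)\wedge(\gamma+2)$ and
$T_N=T$.

\begin{prop}\label{key}
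There are $N_0$ and functions $A_N\ge0$ with $\sup_N\int_{t_N}^{T_N}A_N(t)dt<\infty$ such that, for all $N\ge N_0$ and all $C^1$
functions $\psi:(\R^3)^N\to(0,1]$,
\begin{itemize}
\item[(i)] if $t\in(0,t_N]$, then $\cB_t(\psi)\le\cE_t(\psi)+Ct^{-1/10}+CN^{-2}t^{-9/10}$;
\item[(ii)] if $t\in[t_N,T_N]$, then for all $k$,
\[
\cB_t(\psi)\le\cE_t(\psi)+A_N(t)\int\psi^2\log\Big(\frac{5\psi^2}{\int\psi^2\rho_t}\Big)\rho_t+C_kN^{-k}.
\]
\end{itemize}
\end{prop}

It is important that $A_N$ does not depend on $k$. The proof occupies the rest of the section. We drop the index $t$.

\subsection{Localization}
We split $\{1,\dots,N\}$ into two halves $\cN_1,\cN_2$, of sizes $\lfloor N/2\rfloor$ and $\lceil N/2\rceil$, with empirical measures
$\mu^1,\mu^2$. Let $m_*=\sup_tm_5(f_t)$. We take Lipschitz functions such that $\one_{[3\kappa,\infty)}\le\chi_1\le\one_{[2\kappa,\infty)}$ and
$\one_{[0,m_*+1]}\le\chi_2\le\one_{[0,m_*+2]}$, and we put
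\[
\chi(\bv)=\prod_{l=1,2}\chi_1(\lambda(\mu^l))\,\chi_2(m_5(\mu^l)),\qquad\phi=\chi\psi.
\]
The function $\chi$ has compact support and $|\nabla\chi|\le CN$. On its support, $\lambda(\mu^N)\ge2\kappa$ by concavity, and
$\lambda(\mu^N\star\phi_\eta)\ge\kappa$ if $N$ is large.

\begin{lem}\label{loc}
For all $t>0$ and all $k$,
\[
\cB(\psi)\le\cB(\phi)+C_kN^{-k}\omega^{9/10},\qquad\cE(\phi)\le2\cE(\psi)+C_kN^{-k}.
\]
\end{lem}

\begin{proof}
Since $\lambda(f_t)\ge4\kappa$, and $\lambda$ is a Lipschitz function of finitely many averages, the Marcinkiewicz--Zygmund inequality and
Proposition \ref{relax} show that $\{\chi=1\}$ is overwhelming. By \eqref{hardy}, the norm of the matrix $\bA$ is at most $CN$ in $L^2(\rho)$.
Hence $\cE(\chi)\le C_kN^{-k}$, which gives the second bound.

Let $W=(\cL^*\rho-\partial_t\rho)/\rho$ and $g=1+|p|^2+|\nabla^2f|/f$. In both cases $|a_\eta|+|b_\eta|\le C(|z|^{-2}+\jb z^3)$. In case (N),
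$|\diver b_\eta|\le C(1+|z|^{-2})$ and $|a_\eta(0)|\le C$. Expanding the derivatives, we thus find
\[
|W|\le\frac CN\sum_{i\ne j}\big(|z_{ij}|^{-2}+\jb{v_i}^3\jb{v_j}^3\big)g(v_i)+C\sum_i\big(\jb{v_i}^3g(v_i)+|\bar c(v_i)|\big).
\]
The function $\tilde f=\jb v^3f$ satisfies $\|\nabla\tilde f\|_{L^1}\le C$ and $\|\nabla^3\tilde f\|_{L^1}\le C\|f\|_{3,5}\le C\omega^{3/2}$. By
interpolation, $\|\nabla^2\tilde f\|_{L^1}\le C\omega^{3/4}$. With \eqref{hardy}, \eqref{coef} and \eqref{s3}, this gives
$\E|W|\le CN\omega^{7/8}$. Moreover $\|W\|_{L^{5/4}}\le CN\omega^C$, by Proposition \ref{score} and since $|z|^{-5/2}$ is locally integrable and
$f\le C\omega$. Hence $\|W\|_{L^r}\le CN\omega^{9/10}$ for some $r>1$. As $\cB(\psi)-\cB(\phi)\le\E[|W|\one_{\{\chi<1\}}]$, H\"older's
inequality ends the proof.
\end{proof}

Set $\bar J=\bar ap-\bar b$, so that $2\partial_tf=\diver(f\bar J)$. Then $\cL^*\rho-\partial_t\rho=\frac12\diver(\rho\bY)$ and
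\begin{equation}\label{flux}
\cB(\phi)=-\int\phi\,\nabla\phi\cdot\bY\,\rho,\qquad Y_i=\frac1N\sum_jJ_\eta(v_i,v_j)-\bar J(v_i),
\end{equation}
where $J_\eta(v,w)=a_\eta(z)(p(v)-p(w))$ in case (K), and $J_\eta(v,w)=a_\eta(z)p(v)-b_\eta(z)$ in case (N). We put
$S=\sum_i\jb{v_i}^3|Y_i|^2$.

\subsection{Proof of Proposition \ref{key} for Kac's system}
Let $J(v,w)=a(z)(p(v)-p(w))$, so that $\bar J(v)=\int J(v,w)f(w)dw$, and let $h=(\jb v^3+\jb w^3)|J|^2$.

\step{Step 1: the size of $h$.} By \eqref{s1} and \eqref{s2}, and since $|a(z)|\le C(|z|^{-1}+|z|^3)$,
\begin{equation}\label{hK}
h\le C_\e\tau^{-1}\big(\ell(v)\ell(w)\big)^\e\big(1+|z|^{-2}\wedge\tau^{-1}\big).
\end{equation}
So \eqref{envelope} holds for $t\ge t_N$. Using only $|p(v)-p(w)|\le|p(v)|+|p(w)|$, then \eqref{hardy} and \eqref{s3}, we get
\[
\bar h\le C\int\jb v^9|p|^2f\le C\omega^{1/10}.
\]
For $t\ge1$, \eqref{hK} and \eqref{s1} give $h\le C_\e(\ell(v)\ell(w))^\e|J|$, while $|J|^2=|z|^{\gamma+2}a(z):(p(v)-p(w))^{\otimes2}$. By the
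Cauchy--Schwarz inequality and \eqref{s1}, $\bar h\preceq\sqrt D$. Proposition \ref{relax} then shows that
\begin{equation}\label{integrable}
\int_0^\infty(1+t)^2\,\bar h\,dt<\infty.
\end{equation}

\step{Step 2: the size of $\bY$.} Let $K=\jb v^{3/2}J_\eta$. Then
\begin{equation}\label{split}
\jb{v_i}^{3/2}Y_i=\frac1N\sum_{j\ne i}\big(K(v_i,v_j)-\bar K(v_i)\big)+r(v_i),
\end{equation}
with $r(v)=-\bar K(v)/N+\jb v^{3/2}\int(J_\eta-J)(v,w)f(w)dw$. We have $|J_\eta-J|\le|J|\one_{\{|z|\le\eta\}}$, and
$f(B(v,\eta))\le C\eta^2\le C/N$ by \eqref{hardy}. Hence $|r|^2\le Ch_1/N$, and $S\le2S_K+C\Lambda_h$.

\step{Step 3: the conserved directions.} The matrix $\bA$ vanishes on the vectors $(\alpha+\beta v_i)_i$, so we must remove the
corresponding part of $\bY$. Consider the $\R^4$-valued functions
\[
\xi=(\bar J,\ v\cdot\bar J),\qquad\xi'=(p,\ v\cdot p+3).
\]
Since $J$ and $J_\eta$ are antisymmetric and orthogonal to $z$, we have $\int\xi f=0$ and $\sum_i(Y_i,v_i\cdot Y_i)=-\sum_i\xi(v_i)$. Also
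$\int\xi'f=0$. We put
\[
U=\frac1N\sum_{l=1,2}\Big|\sum_{j\in\cN_l}\xi(v_j)\Big|^2,\qquad U'=\frac1N\sum_{l=1,2}\Big|\sum_{j\in\cN_l}\xi'(v_j)\Big|^2.
\]
Note that $|\xi|^2\le h_1$. Likewise $|\xi'|^2\le h'_1$, where $h'=|\xi'(v)|^2+|\xi'(w)|^2$ satisfies \eqref{envelope} and
$\bar h'\le C\omega^{1/10}$.

We let each half of the particles carry the defect of the other half, so that $\bar J$ is never differentiated. Let
$(P,Q)=-\sum_{j\in\cN_1}\xi(v_j)$ and $n=|\cN_2|$. Let $\bar v$ be the mean of $\mu^2$ and $\Theta=\int|v-\bar v|^2\mu^2(dv)$. We set
\[
Z_i=\frac Pn+\frac{Q-\bar v\cdot P}{n\Theta}(v_i-\bar v)\quad\hbox{for }i\in\cN_2,
\]
and we define $Z_i$ for $i\in\cN_1$ by exchanging the two halves. Then $\sum_{i\in\cN_2}(Z_i,v_i\cdot Z_i)=(P,Q)$. Consequently $\bY-\bZ$ is
orthogonal to all vectors $(\alpha+\beta v_i)_i$. With $(P',Q')=\sum_{i\in\cN_2}\xi'(v_i)$, a direct computation gives
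\[
\frac1\rho\sum_{i\in\cN_2}\diver_{v_i}(\rho Z_i)=\frac{P\cdot P'}n+\frac{(Q-\bar v\cdot P)(Q'-\bar v\cdot P'-5)}{n\Theta}.
\]
We used that the field $\mathbf x=(v_i-\bar v)_{i\in\cN_2}$ leaves $\bar v$ invariant and that
$\diver(\mathbf x/|\mathbf x|^2)=(3n-5)/|\mathbf x|^2$. On the support of $\chi$, we have $|\bar v|\le C$, $\Theta\ge2\kappa$ and
$\sum_i\jb{v_i}^5\le CN$. Therefore, on this set,
\[
\sum_i\jb{v_i}^3|Z_i|^2\le CU,\qquad|\diver(\rho\bZ)|\le C\sqrt{U(1+U')}\,\rho.
\]

\step{Step 4: conclusion.} For $N$ large, $\eta$ is smaller than the constant $r$ of Lemma \ref{ell}. At almost every point of the support of $\chi$, this lemma, applied to $\mu^N$ and to
$v_i\mapsto\nabla_{v_i}\phi$, provides $\alpha,\beta$ such that
$\sum_i\jb{v_i}^{-3}|\nabla_{v_i}\phi-\alpha-\beta v_i|^2\le C\nabla\phi\cdot\bA\nabla\phi$. By Step 3,
\[
|\nabla\phi\cdot(\bY-\bZ)|^2\le C(S+U)\,\nabla\phi\cdot\bA\nabla\phi.
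\]
We insert this in \eqref{flux} and integrate the term in $\bZ$ by parts. This gives
\[
\cB(\phi)\le\frac12\cE(\phi)+\int\psi^2X\rho,\qquad X=C\Big(S_K+\Lambda_h+(1+t)^2U+\frac{1+U'}{(1+t)^2}\Big).
\]
For $t\le1$, Lemma \ref{self} gives $\E[X]\le C\omega^{1/10}$, and (i) follows from Lemma \ref{loc}. For $t\in[t_N,T_N]$, $X$ is
controlled by
\[
A_N(t)=C(1+t)^2\big(\bar h+N^{-\delta}/\tau\big)+C(1+t)^{-2}\omega^{1/10},
\]
and $\|X\|_{L^{5/4}}\le CN^C$ by Proposition \ref{score}. So (ii) follows from \eqref{dv} and Lemma \ref{loc}. Finally,
$\int_{t_N}^{T_N}A_N\le C+CN^{-\delta}(\log N+T_N^3)\le C$ by \eqref{integrable}. \qed

\subsection{Proof of Proposition \ref{key} for the Nanbu-type system}
Now $\bA$ has no null direction, but $J_\eta$ is more singular. On the support of $\chi$, Lemma \ref{ell}-(i) applied to
$\mu^N\star\phi_\eta$ gives $a_\eta(\mu^N,v)\ge c\jb v^{-3}\Id$. So by \eqref{flux},
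\begin{equation}\label{BN}
\cB(\phi)\le\frac14\cE(\phi)+C\int\phi^2S\rho.
\end{equation}

\step{Step 1: distant pairs.} Uniformly in $\eta$, we have $|a_\eta(z)|\le C\jb z^2$, and $|b_\eta(z)|$ is bounded by $C|z|^{\delta-1}$ for
$|z|\le1$ and by $C|z|$ otherwise. Let $J'=-b_\eta(z)\one_{\{|z|\le1/N\}}$ and $K=\jb v^{3/2}(J_\eta-J')$. Then $|K|^2\le h$, with
\[
h=C(\jb v^7+\jb w^7)\big(1+|p(v)|^2+|p(w)|^2+|z|^{2\delta-2}\one_{\{1/N<|z|\le1\}}\big).
\]
By Proposition \ref{score} and \eqref{hardy}, $h$ satisfies \eqref{envelope} and $\bar h\le C\omega^{1/10}$. The identity \eqref{split} holds
with the additional term $\jb{v_i}^{3/2}N^{-1}\sum_{j\ne i}J'(v_i,v_j)$ on the right, and with
\[
r=-\frac{\bar K}N+\jb v^{3/2}\Big[\frac{a_\eta(0)p}N+(\bar a\star\phi_\eta-\bar a)p-(\bar b\star\phi_\eta-\bar b)-\int J'(v,w)f(w)dw\Big].
\]
Since $\gamma\in(-2,0)$, \eqref{hardy} gives $|\nabla\bar a|\le C\jb v$ and $|\nabla\bar b|\le C$. It also gives $\int|J'|f(w)dw\le C/N$ and
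$\int|J'|^2f(w)dw\le C$. Hence $|r|^2\le C(N^{-2}+\eta^2)h_1\le Ch_1/N$, and
\[
S\le3S_K+C\Lambda_h+3S',\qquad S'=\sum_i\jb{v_i}^3\Big|\frac1N\sum_{j\ne i}J'(v_i,v_j)\Big|^2,
\]
with $\E[S']\le C$. Thus $\E[S]\le C\omega^{1/10}$, and (i) follows from \eqref{BN} and Lemma \ref{loc}.

\step{Step 2: close pairs.} Let $t\in[t_N,T]$. Let $\Omega$ be the event that, for each $i$, $\jb{v_i}^6\le N^{\delta/2}$ and at most
$N^{\delta/2}$ other particles lie within distance $1/N$ of $v_i$. It is overwhelming, by the moment bounds and by \eqref{chernoff}, since
$f(B(v,1/N))\le CN^{-2}$. We have $|J'|^2\le CN^{-2\delta}|z|^{-2}$. So on $\Omega$, the Cauchy--Schwarz inequality gives
\[
S'\le\frac C{N^2}\sum_{i\ne j}\jb{v_i}^{-3}|z_{ij}|^{-2}.
\]
We apply Hardy's inequality, in the variable $v_i$, to $\jb{v_i}^{-3/2}\phi\sqrt\rho$. This yields
\[
\int_\Omega\phi^2S'\rho\le\frac CN\sum_i\int\Big(\frac{|\nabla_{v_i}\phi|^2}{\jb{v_i}^3}+\phi^2(1+|p(v_i)|^2)\Big)\rho
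\le\frac CN\cE(\phi)+C\int\phi^2\Lambda_h\rho.
\]
As in the proof of Lemma \ref{loc}, $S'$, $S_K$ and $\Lambda_h$ are bounded by $CN^C$ in $L^{5/4}$. In particular
$\E[S'\one_{\Omega^c}]\le C_kN^{-k}$. For $N$ large, \eqref{BN} becomes
\[
\cB(\phi)\le\frac12\cE(\phi)+C\int\psi^2(S_K+\Lambda_h)\rho+C_kN^{-k}.
\]
We obtain (ii) from \eqref{dv} and Lemma \ref{loc}, with $A_N(t)=C(\omega^{1/10}+N^{-\delta}/\tau)$. \qed

\section{Chaos with the optimal rate}\label{secend}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $N\ge N_0$ and $t>0$. We may also assume that $\eta>0$, by Proposition \ref{singular}. By approximation in
$L^1(F^N_t+\rho_t)$, it suffices to prove that for $\varphi\in C_c^\infty((\R^3)^N)$ with values in $[0,1]$,
\begin{equation}\label{goal}
\int\varphi\,dF^N_t\le C\Big(\int\varphi\rho_t\Big)^\theta+CN^{-3/2}.
\end{equation}

\step{Step 1: the backward equation.} For $s\in[0,t]$, let $u_s(\bv)\in[0,1]$ be the expectation of $\varphi(\bV_{t-s})$ for the system
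started from $\bv$. The left-hand side of \eqref{goal} equals $\int u_0\rho_0$. The function $u$ is continuous, it is $C^{1,2}$ for $s<t$, and
$\partial_su+\cL u=0$. In case (K), this holds because the coefficients are smooth and the paths stay on spheres. In case (N), it
follows from interior Schauder estimates, since the coefficients are locally Lipschitz and $\bA\ge c_{N,\eta}\Id$, thanks to the term $a_\eta(0)/N$.

Let $\alpha\in(0,1/2]$ and let $q(s)\ge2$ be absolutely continuous. Put $\psi_s=(\alpha+u_s/2)^{q(s)/2}$ and $m(s)=\int\psi_s^2\rho_s$. The chain
rule gives, on $(0,t)$,
\begin{equation}\label{derivative}
m'=\frac{q'}q\int\psi_s^2\log(\psi_s^2)\rho_s+\frac{2(q-1)}q\,\cE_s(\psi_s)-\cB_s(\psi_s).
\end{equation}
To justify it, replace $\rho_s$ by $\zeta_L\rho_s$, with $\zeta_L$ a cutoff at distance $L$, and integrate in time. As $L\to\infty$,
$\cL^*(\zeta_L\rho_s)\to\cL^*\rho_s$ in $L^1$, since $\rho_s$ is in the Schwartz class, and the term in $\cE_s$ converges monotonically.
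Observe that $2(q-1)/q\ge1$.

\step{Step 2: the initial layer.} Take $\alpha=1/2$ and $q=2$, so that $4m(s)=1+\int(2u_s+u_s^2)\rho_s$. By \eqref{derivative} and Proposition
\ref{key}-(i), $m(0)\le m(s)+CN^{-3/2}$ for $s\le t\wedge t_N$. Hence
\begin{equation}\label{layer}
\int u_0\rho_0\le\frac32\int u_s\rho_s+CN^{-3/2}.
\end{equation}
This proves \eqref{goal} if $t\le t_N$. From now on $t>t_N$, and we put $t_*=t\wedge T_N$.

\step{Step 3: intermediate times.} Take $\alpha=N^{-2}/2$ and $q(s)=2\exp(\int_{t_N}^sA_N)$. Then $q\le q_*$, for a constant $q_*$
independent of $N$, and $m\ge(2N^2)^{-q_*}$. We use Proposition \ref{key}-(ii) with $k=2q_*+1$. Since $q'/q=A_N$, \eqref{derivative} gives
\[
m'\ge A_N\,m\log(m/5)-Cm/N,\qquad\hbox{whence}\qquad\Big(\frac{\log m}q\Big)'\ge-A_N-\frac CN.
\]
Integrating over $[t_N,t_*]$, we get $m(t_N)^{1/2}\le Cm(t_*)^{1/q(t_*)}$. With $\theta=1/q_*$, and since $0\le u\le1$, it follows that
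\begin{equation}\label{middle}
\int u_{t_N}\rho_{t_N}\le C\Big(\int u_{t_*}\rho_{t_*}\Big)^\theta+CN^{-2}.
\end{equation}
Together with \eqref{layer}, this proves \eqref{goal} if $t\le T_N$, and in particular in case (N).

\step{Step 4: large times.} In case (K), $M^{\otimes N}$ is invariant, so that $\int u_{T_N}M^{\otimes N}=\int\varphi M^{\otimes N}$. For $t>T_N=N^{\delta/4}$,
Proposition \ref{relax} gives
\[
\int u_{T_N}\rho_{T_N}\le\int\varphi\rho_t+N\|f_{T_N}-M\|_{L^1}+N\|f_t-M\|_{L^1}\le\int\varphi\rho_t+CN^{-2q_*}.
\]
We insert this in \eqref{middle} and use \eqref{layer} again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rates}]
Let $X\ge0$ be a function of $\bv$ with $\|X\|_{L^{2/\theta}(\rho_t)}\le\e$. By Theorem \ref{main} and Markov's inequality,
$F^N_t(X>x)\le C(\e/x)^2+CN^{-3/2}$. Hence for all $L>0$,
\begin{equation}\label{transfer}
\E[X(\bV_t)\wedge L]\le C\e+CLN^{-3/2}.
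\end{equation}

For (i), take $X=W_2^2(\mu^N,f_t)$. The moments of $f_t$ being bounded, \cite[Theorem 2]{FGui} gives
$\rho_t(X\ge x)\le Ce^{-cNx^2}\one_{\{x\le1\}}+C_kN(Nx)^{-k}$ for every $k\geq 2$. So we may take $\e=CN^{-1/2}$, and we choose $L=N$. It remains to
note that $\E[(X(\bV_t)-N)_+]\le\E[X(\bV_t)^2]/N\le C/N$. Indeed, $X\le2m_2(\mu^N)+2m_2(f_0)$, and $\E[m_2(\mu^N_t)^2]\le C$. This last bound
follows from the conservation of energy in case (K), and from the propagation of the fourth moment
\cite[Proposition 4.1]{FH} in case (N).

For (ii), take $X=|\int\varphi\,d(\mu^N-f_t)|^2\le4$ and $\e=C/N$, by Hoeffding's inequality. For (iii), fix a measurable
$\varphi:(\R^3)^k\to[-1,1]$. Take for $X\leq 2$ the distance between $\int\varphi f_t^{\otimes k}$ and the average of $\varphi$ over
$n=\lfloor N/k\rfloor$ disjoint blocks of particles. Then $\e=Cn^{-1/2}$, and we conclude by \eqref{transfer} and exchangeability.
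\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
For $\eta>0$, the generator is symmetric with respect to the Lebesgue measure. So $F^N_t$ has a density, and
$\int(F^N_t)^2\le\|f_0\|_{L^2}^{2N}\le e^{CN}$. This extends to $\eta=0$ by Proposition \ref{singular}. Let $X=\log^+(F^N_t/\rho_t)(\bV_t)$. Since
$\rho_t(F^N_t/\rho_t>e^x)\le e^{-x}$, Theorem \ref{main} gives
\[
\Pr(X>x)\le Ce^{-\theta x}+CN^{-3/2}.
\]
On the other hand, $X\le\log^+F^N_t(\bV_t)+CN+B|\bV_t|^2$ by Lemma \ref{lower}. We have $|\bV_t|=|\bV_0|$ and
$\Pr(\log F^N_t(\bV_t)>x)\le e^{CN-x}$. Hence $\E[X^3]\le CN^3$. Using the first bound for $x\le N^{3/2}$ and the second one beyond,
\[
NH(F^N_t|\rho_t)\le\E[X]\le C+C\int_{N^{3/2}}^\infty N^3x^{-3}dx\le C.\qedhere
\]
\end{proof}

\appendix
\section{Kac's system without cutoff}

\begin{prop}\label{singular}
Fix $N\ge2$. The system \eqref{kac} with $\eta=0$ and initial law $f_0^{\otimes N}$ has a pathwise unique solution, in which the particles never
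meet. On any bounded time interval, it coincides with the solution with cutoff $\eta$ with a probability tending to $1$ as
$\eta\to0$.
\end{prop}

\begin{proof}
The coefficients are smooth away from collisions, and the energy is conserved. So the systems with parameters $\eta'\le\eta$, driven by the
same noise, coincide until two particles come within distance $\eta$. It suffices to show that, for the system with cutoff $\eta$, the
probability that this happens before a given time $t$ tends to $0$. Since $f_0^{\otimes N}\ll M^{\otimes N}$, we may start from
$M^{\otimes N}$. The process is then stationary and reversible.

Let $\varphi$ be a smooth function of $|v_1-v_2|/\eta$, equal to $1$ if $|v_1-v_2|\le\eta$ and to $0$ if $|v_1-v_2|\ge2\eta$. The forward--backward
martingale decomposition of Lyons and Zheng \cite{LZ} and Doob's inequality give
\[
\E\Big[\sup_{s\le t}\varphi(\bV_s)^2\Big]\le C\int\big(\varphi^2+t\,\nabla\varphi\cdot\bA\nabla\varphi\big)M^{\otimes N}.
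\]
The pair $(1,2)$ does not contribute to $\nabla\varphi\cdot\bA\nabla\varphi$, because $a(z)z=0$. The other pairs contribute at most
$C\eta^{-2}\one_{\{|v_1-v_2|\le2\eta\}}\sum_{j\ge3}(|a(z_{1j})|+|a(z_{2j})|)$. The right-hand side above is thus at most $C_{N,t}\,\eta$, and we sum over
all pairs.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Car} K. Carrapatoso, Propagation of chaos for the spatially homogeneous Landau equation for Maxwellian molecules,
\emph{Kinet. Relat. Models} 9 (2016).

\bibitem{CDH} K. Carrapatoso, L. Desvillettes, L. He, Estimates for the large time behavior of the Landau equation in the Coulomb case,
\emph{Arch. Ration. Mech. Anal.} 224 (2017).

\bibitem{CG} J. A. Carrillo, S. Guo, From Fisher information decay for the Kac model to the Landau--Coulomb hierarchy, preprint (2025).

\bibitem{PLS} V. H. de la Pe\~na, T. L. Lai, Q.-M. Shao, \emph{Self-normalized processes}, Springer, 2009.

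\bibitem{Des} L. Desvillettes, Entropy dissipation estimates for the Landau equation in the Coulomb case and applications,
\emph{J. Funct. Anal.} 269 (2015).

\bibitem{DV} L. Desvillettes, C. Villani, On the spatially homogeneous Landau equation for hard potentials, Part I,
\emph{Comm. Partial Differential Equations} 25 (2000).

\bibitem{FLW} X. Feng, C. Liu, Z. Wang, Uniform-in-time relative entropy estimates for Kac's approximation of the Landau equation,
arXiv:2608.29815.

\bibitem{FW1} X. Feng, Z. Wang, Kac's program for the Landau equation, arXiv:2506.14309.

\bibitem{FW2} X. Feng, Z. Wang, Quantitative Kac's particle approximation for the Landau equation with Coulomb interactions,
arXiv:2612.05077.

\bibitem{Fou} N. Fournier, Uniqueness of bounded solutions for the homogeneous Landau equation with a Coulomb potential,
\emph{Comm. Math. Phys.} 299 (2010).

\bibitem{FGue} N. Fournier, H. Gu\'erin, Well-posedness of the spatially homogeneous Landau equation for soft potentials,
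\emph{J. Funct. Anal.} 256 (2009).

\bibitem{FGui} N. Fournier, A. Guillin, On the rate of convergence in Wasserstein distance of the empirical measure,
\emph{Probab. Theory Related Fields} 162 (2015).

\bibitem{FGui2} N. Fournier, A. Guillin, From a Kac-like particle system to the Landau equation for hard potentials and Maxwell molecules,
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 50 (2017).

\bibitem{FH} N. Fournier, M. Hauray, Propagation of chaos for the Landau equation with moderately soft potentials,
\emph{Ann. Probab.} 44 (2016); numbering as in arXiv:1501.01802.

\bibitem{Gr} L. Gross, Logarithmic Sobolev inequalities, \emph{Amer. J. Math.} 97 (1975).

\bibitem{GS} N. Guillen, L. Silvestre, The Landau equation does not blow up, \emph{Acta Math.} 234 (2025); arXiv:2311.09420.

\bibitem{JW} P.-E. Jabin, Z. Wang, Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels,
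\emph{Invent. Math.} 214 (2018).

\bibitem{LZ} T. Lyons, W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result,
\emph{Ast\'erisque} 157--158 (1988).

\bibitem{MPS} E. Miot, M. Pulvirenti, C. Saffirio, On the Kac model for the Landau equation, \emph{Kinet. Relat. Models} 4 (2011).

\bibitem{Tab1} C. Tabary, Propagation of chaos for the Landau equation with very soft and Coulomb potentials, arXiv:2506.15795.

\bibitem{Tab2} C. Tabary, Weak-strong uniqueness for the Landau equation by a relative entropy method, arXiv:2505.21120.

\bibitem{TV} G. Toscani, C. Villani, On the trend to equilibrium for some dissipative systems with slowly increasing a priori bounds,
\emph{J. Statist. Phys.} 98 (2000).

\bibitem{Vil} C. Villani, On the spatially homogeneous Landau equation for Maxwellian molecules,
\emph{Math. Models Methods Appl. Sci.} 8 (1998).

\end{thebibliography}

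\end{document}
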